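# Boundary regularity for integro-differential equations in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for stable operators of order $2s$, $s\in(0,1)$, in an arbitrary bounded convex domain $\Omega\subset\mathbb R^n$. For every nondegenerate symmetric stable operator $L$, however singular its spectral measure, we prove that $Lu\in L^2(\Omega)$ forces all directional derivatives of order $2s$ of $u$ to lie in $L^2(\Omega)$. The estimate does not depend on $\Omega$ and is uniform as $s\uparrow1$. It follows from a nonlocal Miranda–Talenti inequality, which comes from a quadratic form of Lorentzian signature.

As a consequence, we solve nonconvex fully nonlinear equations with measurable kernels in convex domains, with no restriction in the plane and under an explicit dimension-free condition in general. For concave equations with Hölder data we obtain $L^p$ estimates for all $p<2/s$, and this threshold is sharp.

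## 1. Introduction and results

For second order equations, regularity at the boundary rests on two classical theories. In smooth domains one has Krylov's estimate. In convex domains, with no smoothness at all, one has the inequality
$$\|D^2u\|_{L^2(\Omega)}\le\|\Delta u\|_{L^2(\Omega)}\qquad\text{when } u=0\text{ on }\partial\Omega. \tag{1.1}$$
It goes back to Kadlec, Ladyzhenskaya, Miranda and Talenti; see [Ka, LU, Ta, Gri]. It is the basis of the theory of strong solutions for equations with measurable coefficients [Ta, Ca, SS].

Ros-Oton and Serra [RS] found the nonlocal counterpart of the first theory. For fully nonlinear equations built from stable operators in $C^{2,\gamma}$ domains, they proved that $u/d^s\in C^{s+\gamma}(\overline\Omega)$, where $d$ is the distance to the boundary. Our purpose is to establish the counterpart of the second.

Throughout, $n\ge2$ and $s\in[s_0,1)$ for some $s_0>0$. For $\theta\in\mathbb R^n$, the *derivative of order $2s$ in the direction $\theta$* is
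$$D_\theta u(x)=c_s\int_{\mathbb R}\Big(\frac{u(x+r\theta)+u(x-r\theta)}2-u(x)\Big)\frac{dr}{|r|^{1+2s}},$$
normalized to have symbol $-|\theta\cdot\xi|^{2s}$. The symmetric stable operators are
$$Lu=\int_{S^{n-1}}D_\theta u\,d\mu(\theta),\qquad \mu\ge0, \tag{1.2}$$
and their natural ellipticity condition is
$$\mu(S^{n-1})\le\Lambda,\qquad \inf_{|\xi|=1}\int_{S^{n-1}}|\theta\cdot\xi|^{2s}d\mu(\theta)\ge\lambda>0. \tag{1.3}$$
We write $d\theta$ for the uniform probability measure on the sphere. The operator $L_0$ with $d\mu=d\theta$ is a multiple of $-(-\Delta)^s$, and it satisfies (1.3) with constants $1/n$ and $1$. The class $\mathcal L_*$ of [RS] consists of the operators with $d\mu=m(\theta)d\theta$, where $m$ is even and $\lambda\le m\le\Lambda$.

In smooth domains and for smooth kernels, Grubb [Gr] described the solutions with $L^2$ data exactly. For rougher kernels or domains, the known results are of a different kind:

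- Hölder estimates [RS2, RV, GR];
- Besov and Sobolev estimates in Lipschitz domains [BN, MY];
- estimates weighted by powers of $d$ [DR];
- a version of Dahlberg's theorem [CFR].

To our knowledge, no analogue of (1.1) was known in convex domains, even for the fractional Laplacian.

There is a reason for this. When $s\ge\frac12$, solutions do not belong to $H^{2s}$, not even in a ball, because they behave like $d^s$. Each $D_\theta u$ then has size $d^{-s}$ just outside $\Omega$. It can be square integrable inside only thanks to a cancellation. In smooth domains this cancellation is seen by flattening the boundary, which is not possible here.

### 1.1. Linear equations

Let $H^s_\Omega$ be the space of functions in $H^s(\mathbb R^n)$ that vanish outside $\Omega$. Under (1.3), for each $f\in L^2(\Omega)$ there is a unique weak solution $u\in H^s_\Omega$ of $Lu=f$ in $\Omega$. We set
$$X(\Omega)=\{u\in H^s_\Omega:\ (-\Delta)^su\in L^2(\Omega)\}.$$

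**Theorem 1.1.** *Let $\Omega$ be any bounded convex domain, and let $L$ be any operator of the form (1.2)–(1.3). Let $u\in H^s_\Omega$ solve $Lu=f$ in $\Omega$, with $f\in L^2(\Omega)$. Then*
$$\sup_{|\theta|=1}\|D_\theta u\|_{L^2(\Omega)}\le C\|f\|_{L^2(\Omega)},$$
*where $C$ depends only on $n$, $s_0$, $\lambda$ and $\Lambda$. In particular, every such $L$ is an isomorphism from the same space $X(\Omega)$ onto $L^2(\Omega)$.*

The measure $\mu$ may be singular, as it is for $L=D_{e_1}+\dots+D_{e_n}$.

### 1.2. The main inequality

**Theorem 1.2.** *Let $\Omega$ be any bounded convex domain and let $u\in X(\Omega)$. Then, for all $\theta,\theta'\in\mathbb R^n$,*
$$\int_\Omega\big(D_{\theta+\theta'}u-D_\theta u-D_{\theta'}u\big)^2dx\le4\int_\Omega D_\theta u\,D_{\theta'}u\,dx. \tag{1.4}$$
*Moreover,*
$$\int_\Omega\int_{S^{n-1}}(D_\theta u-L_0u)^2\,d\theta\,dx\le\frac{2s(n-1)}{n+2s}\int_\Omega(L_0u)^2dx. \tag{1.5}$$

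For $s=1$, (1.4) reads $\int u_{\theta\theta'}^2\le\int u_{\theta\theta}u_{\theta'\theta'}$, and (1.5) is exactly (1.1). A consequence of (1.4) is that $\int_\Omega L_1u\,L_2u\ge0$ for any two operators of the form (1.2).

### 1.3. Fully nonlinear equations with measurable kernels

Consider the Isaacs operator
$$\mathrm I(u,x)=\inf_b\sup_a\big(L_{ab}u(x)+c_{ab}(x)\big).$$
Here $a,b$ range over countable sets, and $L_{ab}$ is of the form (1.2) with a measure $\mu_{ab}(x,\cdot)$. Both $\mu_{ab}$ and $c_{ab}$ are only measurable in $x$.

**Theorem 1.3.** *Let $\Omega$ be any bounded convex domain, and assume that $F:=\sup_{a,b}|c_{ab}|\in L^2(\Omega)$. Assume one of the following.*

(i) *$n=2$, and all the measures $\mu_{ab}(x,\cdot)$ satisfy (1.3).*

(ii) *$d\mu_{ab}=m_{ab}(x,\theta)d\theta$, with $\lambda\le m_{ab}\le\Lambda$ and $s(\Lambda-\lambda)^2\le2\lambda\Lambda$.*

(iii) *$L_{ab}=\sigma_{ab}(x)L_1+\tau_{ab}(x)L_2$, with $\lambda\le\sigma_{ab},\tau_{ab}\le\Lambda$, where $L_1,L_2$ are fixed operators of the form (1.2) and $L_1+L_2$ satisfies (1.3).*

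*Then there is a unique $u\in X(\Omega)$ with $\mathrm I(u,x)=0$ a.e. in $\Omega$, and*
$$\sup_{|\theta|=1}\|D_\theta u\|_{L^2(\Omega)}\le C\|F\|_{L^2(\Omega)},$$
*where $C$ depends only on $n$, $s_0$, $\lambda$ and $\Lambda$.*

The condition in (ii) holds in every dimension and for every $s$ if $\Lambda/\lambda\le2+\sqrt3$. It allows ratios of order $1/s$ when $s$ is small. By comparison, the Cordes–Nirenberg estimates in [CS2, FR] are interior Hölder estimates with a non-explicit smallness condition.

The second order models of the three cases are in [Ta, SS, BE]. For kernels that are not homogeneous, top order estimates can fail even with uniformly continuous coefficients [Ry].

### 1.4. Concave equations

For the Bellman equations of [RS], no restriction on the dimension or on the ellipticity is needed.

**Theorem 1.4.** *Let $\Omega$ be any bounded convex domain and let $\gamma\in(0,1)$. Let $\mathrm Iu=\inf_aL_au$, where $L_a\in\mathcal L_*$ and $\|m_a\|_{C^\gamma(S^{n-1})}\le\Lambda$. Let $f\in C^\gamma(\overline\Omega)$, and let $u\in C(\mathbb R^n)$ be a viscosity solution of $\mathrm Iu=f$ in $\Omega$ with $u=0$ outside $\Omega$. Then, for every $1\le p<2/s$,*
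$$\Big\|\sup_{|\theta|=1}|D_\theta u|\Big\|_{L^p(\Omega)}\le C\|f\|_{C^\gamma(\overline\Omega)},$$
*where $C$ depends only on $\Omega$, $s$, $p$, $\gamma$, $\lambda$ and $\Lambda$.*

The conclusion fails for every $p>2/s$, already for the fractional Laplacian in the plane; see Remark 6.4.

Three things are not proved here. We do not treat measurable kernels of arbitrary ellipticity ratio when $n\ge3$. We do not compare the strong solutions of Theorem 1.3 with viscosity solutions. Finally, the endpoint $p=2/s$ in Theorem 1.4 is left open.

### 1.5. Ingredients of the proof

Inequality (1.1) is proved by integrating the $2\times2$ minors of $D^2u$, which leaves a boundary term with a sign. In our setting the Hessian at $x$ is replaced by the function $g_x(\theta)=D_\theta u(x)$. For each two-dimensional subspace $\Pi$, the minor is replaced by a quadratic form $Q$ in $g_x|_\Pi$ with two properties.

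First, $\int_{\mathbb R^n}Q(g_x)\,dx=0$. Second, $Q$ has only one positive direction, and $Q(g)\le0$ whenever $g$ vanishes somewhere.

If $x$ lies outside a convex domain, some line through $x$ parallel to $\Pi$ misses the domain. Then $g_x$ vanishes in that direction, and hence $Q(g_x)\le0$. Thus the whole exterior plays the role of the boundary term, and $\int_\Omega Q(g_x)\,dx\ge0$. The singular layer near $\partial\Omega$ contributes nothing, because the profile $(x\cdot\nu)_+^s$ lies on the null cone of $Q$.

The form $Q$ is classical in another context. It is the invariant form of a spherical representation of $SL_2(\mathbb R)$, used for instance by Monod and Py [MP]. For $s=\frac12$ it is a multiple of the mixed area of planar convex bodies.

Theorem 1.3 then follows by Campanato's fixed point argument [Ca], with the normalization of Smears and Süli [SS]. The proof of Theorem 1.4 is independent. It combines the blow-up method of [RS] with the fact that a convex surface has finite total curvature.

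In Section 2 we introduce $Q$, and in Section 3 we prove the basic inequality in smooth domains. Section 4 contains the proofs of Theorems 1.1 and 1.2. Theorems 1.3 and 1.4 are proved in Sections 5 and 6.

## 2. A Lorentzian quadratic form

**Lemma 2.1.** *There are $c_0\in(0,1)$ and numbers $w_k=w_{-k}$, $k\in\mathbb Z\setminus\{0\}$, such that*
$$|\sin\varphi|^{2s}=c_0\Big(1-\sum_{k\ne0}w_ke^{2ik\varphi}\Big),\qquad0<w_k\le\frac s{1+s},\qquad\sum_{k\neq0}w_k=1.$$

*Proof.* Let $c_k=\frac1\pi\int_0^\pi\sin^{2s}\varphi\,\cos2k\varphi\,d\varphi$. Integrating the derivative of $\sin^{2s+1}\varphi\,\cos(2k+1)\varphi$ over $(0,\pi)$ gives
$$(k+1+s)c_{k+1}=(k-s)c_k.$$
Hence $w_k=-c_k/c_0$ is positive and decreasing for $k\ge1$, with $w_1=s/(1+s)$ and $w_k=O(k^{-1-2s})$. The Fourier series converges absolutely, and evaluating it at $\varphi=0$ gives $\sum w_k=1$. $\square$

Fix a two-dimensional subspace $\Pi\subset\mathbb R^n$, and let $e_\varphi$ parametrize its unit circle by the angle. We identify a $\pi$-periodic function of $\varphi$ with its even, $2s$-homogeneous extension to $\Pi$. Write
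$$\hat g_k=\frac1\pi\int_0^\pi g(e_\varphi)e^{-2ik\varphi}d\varphi,\qquad N(g)^2=\sum_{k\ne0}\frac{|\hat g_k|^2}{w_k}.$$
Let $\mathcal H$ be the space of real functions $g$ with $N(g)<\infty$. By the Cauchy–Schwarz inequality, these functions are continuous and
$$|g(e_\varphi)-\hat g_0|\le N(g). \tag{2.1}$$
On $\mathcal H$ we define
$$Q(g,h)=\hat g_0\hat h_0-\sum_{k\ne0}\frac{\hat g_k\overline{\hat h_k}}{w_k},\qquad Q(g)=Q(g,g)=\hat g_0^{\,2}-N(g)^2.$$

**Lemma 2.2.** *Let $g\in\mathcal H$.*

(a) *If $g(\theta)=0$ for some $\theta\ne0$, then $Q(g)\le0$.*

(b) *If $\theta,\theta'\in\Pi$ are linearly independent, then*
$$\frac2{c_0}|\theta\wedge\theta'|^{2s}\,Q(g)\le4g(\theta)g(\theta')-\big(g(\theta+\theta')-g(\theta)-g(\theta')\big)^2.$$

*Proof.* Part (a) follows from (2.1).

For (b), let $V_\theta(\eta)=c_0^{-1}|\theta\wedge\eta|^{2s}$. By Lemma 2.1, $V_\theta\in\mathcal H$ and
$$Q(g,V_\theta)=g(\theta)\qquad\text{for all }g\in\mathcal H.$$
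In particular $Q(V_\theta)=0$. Any two of $V_\theta$, $V_{\theta'}$, $V_{\theta+\theta'}$ have the same product $q=c_0^{-1}|\theta\wedge\theta'|^{2s}$. Hence $W=V_{\theta+\theta'}-V_\theta-V_{\theta'}$ is $Q$-orthogonal to $V_\theta$ and $V_{\theta'}$, and $Q(W)=-2q$.

Write
$$g=\frac{g(\theta')}qV_\theta+\frac{g(\theta)}qV_{\theta'}-\frac{Q(g,W)}{2q}W+h.$$
Then $h$ is $Q$-orthogonal to $V_\theta$, $V_{\theta'}$ and $W$. In particular $h(\theta)=0$, so that $Q(h)\le0$ by (a). Therefore
$$Q(g)\le\frac{2g(\theta)g(\theta')}q-\frac{Q(g,W)^2}{2q},$$
which is the claim. $\square$

We now introduce the operators
$$T_ku=T^\Pi_ku=\frac1\pi\int_0^\pi e^{-2ik\varphi}D_{e_\varphi}u\,d\varphi.$$
Thus $T_ku(x)$ are the Fourier coefficients of $g_x(\theta)=D_\theta u(x)$. Note that $T_0$ is of the form (1.2).

**Lemma 2.3.** *If $u\in C_c^\infty(\mathbb R^n)$, then $g_x\in\mathcal H$ for a.e. $x$, the function $Q(g_x)$ is integrable, and $\int_{\mathbb R^n}Q(g_x)\,dx=0$.*

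*Proof.* We have $|e_\varphi\cdot\xi|^{2s}=|\xi_\Pi|^{2s}|\sin(\varphi-\psi)|^{2s}$, where $\xi_\Pi$ is the projection of $\xi$ on $\Pi$ and $e_\psi\perp\xi_\Pi$. By Lemma 2.1, the modulus of the symbol of $T_k$ is $w_k$ times that of $T_0$. Plancherel's identity gives
$$\sum_{k\ne0}\frac1{w_k}\int_{\mathbb R^n}|T_ku|^2=\sum_{k\ne0}w_k\int_{\mathbb R^n}|T_0u|^2=\int_{\mathbb R^n}|T_0u|^2.\qquad\square$$

Our goal is the following inequality, where norms are taken in $L^2(\Omega)$:
$$\sum_{k\ne0}\frac1{w_k}\|T_k^\Pi u\|^2\le\|T^\Pi_0u\|^2\qquad\text{for every }\Pi. \tag{2.2}$$

**Lemma 2.4.** *Assume that $\theta\mapsto D_\theta u$ is continuous with values in $L^2(\Omega)$, and that (2.2) holds. Then (1.4) holds.*

*Proof.* Let $\theta,\theta'$ span $\Pi$. By (2.2), for a.e. $x\in\Omega$ the numbers $T_ku(x)$ are the coefficients of a function $g_x\in\mathcal H$, and $\int_\Omega Q(g_x)\,dx\ge0$.

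Also $\sum\|T_ku\|<\infty$, so the Fourier series of $\varphi\mapsto D_{e_\varphi}u$ converges absolutely in $L^2(\Omega)$. Hence, for each $\eta\in\Pi$, we have $g_x(\eta)=D_\eta u(x)$ a.e. It remains to integrate Lemma 2.2(b) over $\Omega$. Linearly dependent vectors are covered by continuity. $\square$

## 3. The inequality in smooth domains

In this section $\Omega$ is a bounded convex $C^\infty$ domain. Let $\varrho\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to $d$ near $\partial\Omega$. Let $\mathcal E$ be the space of functions $u=\varrho^sv$ with $v\in C^\infty(\overline\Omega)$, extended by zero.

We will use that, for any unit vector $\nu$,
$$D_\theta(x\cdot\nu)_+^s=0\quad\text{in }\{x\cdot\nu>0\},\qquad\text{for all }\theta; \tag{3.1}$$
see [RS, Section 2]. We also need an elementary bound.

**Lemma 3.1.** *Let $0\le\sigma<2s$ and $r>0$. Assume that $|h(y)|\le A(r+|y-x|)^\sigma$ in $\mathbb R^n$, and that $|D^2h|\le Ar^{\sigma-2}$ in $B_{r/2}(x)$. Then $|D_\theta h(x)|\le CAr^{\sigma-2s}$ for $|\theta|=1$.*

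*Proof.* Split the integral defining $D_\theta h(x)$ at distance $r/2$. $\square$

**Proposition 3.2.** *If $u\in\mathcal E$, then $\theta\mapsto D_\theta u$ is continuous with values in $L^2(\Omega)$, and (2.2) holds.*

*Proof.* Constants in this proof may depend on $u$, $s$ and $\Omega$. Fix $\beta$ with $\max\{0,2s-1\}<\beta<s$. For $z\in\partial\Omega$, with inner normal $\nu$, set
$$\ell(y)=(y-z)\cdot\nu,\qquad P_z=v(z)\,\ell_+^s.$$
The signed distance to $\partial\Omega$ differs from $\ell$ by $O(|y-z|^2)$ near $z$. Therefore
$$|u(y)|\le C|y-z|^s\quad\text{and}\quad|u(y)-P_z(y)|\le C|y-z|^{s+\beta}\qquad\text{in }\mathbb R^n. \tag{3.2}$$

*Step 1.* Let $x\in\Omega$ be close to $\partial\Omega$, let $z$ be its nearest boundary point, and let $r=d(x)$. In $B_{r/2}(x)$ we have
$$u-P_z=\ell^s\big(v\,(d/\ell)^s-v(z)\big).$$
The derivatives of order $j\le2$ of the second factor are $O(r^{1-j})$. Thus $|D^2(u-P_z)|\le Cr^{s-1}$ in this ball. By (3.1), (3.2) and Lemma 3.1,
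$$|D_\theta u(x)|\le Cd(x)^{\beta-s}\qquad\text{for }|\theta|=1.$$
Since $\beta-s>-\frac12$, the right hand side is in $L^2(\Omega)$. The continuity in $\theta$ follows by dominated convergence.

*Step 2.* Let $\eta_\varepsilon$ be a standard mollifier supported in $B_\varepsilon$. Set $u_\varepsilon=u*\eta_\varepsilon$ and $g_x^\varepsilon(\theta)=D_\theta u_\varepsilon(x)$ for $\theta\in\Pi$. We bound $Q(g_x^\varepsilon)$ from above outside $\Omega_\varepsilon=\{x\in\Omega:d(x)>2\varepsilon\}$.

Assume first that $\operatorname{dist}(x,\Omega)>2\varepsilon$. By convexity, there is a hyperplane through $x$ that misses the support of $u_\varepsilon$. It is parallel to some unit vector $\tau\in\Pi$. Then $g_x^\varepsilon(\tau)=0$, and Lemma 2.2(a) gives $Q(g_x^\varepsilon)\le0$.

Assume next that $|x-z|\le2\varepsilon$ for some $z\in\partial\Omega$. Choose an orthonormal basis $\tau,\tau'$ of $\Pi$ with $\tau\perp\nu$. The function $P_z*\eta_\varepsilon$ is constant in the direction $\tau$. Using (3.2), apply Lemma 3.1 with $r=\varepsilon$ to $(u-P_z)*\eta_\varepsilon$ and to $u_\varepsilon$. This gives
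$$|g_x^\varepsilon(\tau)|\le C\varepsilon^{\beta-s},\qquad|g_x^\varepsilon(\tau')|\le C\varepsilon^{-s}.$$
By Lemma 2.2(b),
$$Q(g_x^\varepsilon)\le2c_0\,g_x^\varepsilon(\tau)g_x^\varepsilon(\tau')\le C\varepsilon^{\beta-2s}.$$
The set of these points $x$ has measure at most $C\varepsilon$.

*Step 3.* Lemma 2.3 and Step 2 yield
$$\sum_{k\ne0}\frac1{w_k}\int_{\Omega_\varepsilon}|T_ku_\varepsilon|^2\le\int_{\Omega_\varepsilon}|T_0u_\varepsilon|^2+C\varepsilon^{1+\beta-2s}.$$
In $\Omega_\varepsilon$ we have $T_ku_\varepsilon=(T_ku)*\eta_\varepsilon$, and this involves only the values of $T_ku$ in $\Omega$. Hence the integral on the right is at most $\|T_0u\|^2_{L^2(\Omega)}$. Since $\beta>2s-1$, letting $\varepsilon\downarrow0$ and using Fatou's lemma we obtain (2.2). $\square$

## 4. Linear equations

We first show that (1.4) is coercive for every nondegenerate measure.

**Lemma 4.1.** *Let $H$ be a real Hilbert space. Let $G:\mathbb R^n\to H$ satisfy $G(t\theta)=|t|^{2s}G(\theta)$ and*
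$$\|G(\theta+\theta')-G(\theta)-G(\theta')\|^2\le4\langle G(\theta),G(\theta')\rangle$$
*for all $t,\theta,\theta'$. Then $M=\sup_{|\theta|=1}\|G(\theta)\|$ is finite, and*
$$\|G(\theta)-G(\theta')\|\le4M|\theta-\theta'|^s\qquad\text{on }S^{n-1}. \tag{4.1}$$
*Moreover, if $\mu$ satisfies (1.3), then $M\le C\|\int G\,d\mu\|$, with $C$ depending only on $n,s_0,\lambda,\Lambda$.*

*Proof.* The hypothesis implies that $p(\theta)=\|G(\theta)\|^{1/2}$ is subadditive. Hence $M<\infty$. Applying the hypothesis to the pair $\theta'$, $\theta-\theta'$ gives
$$\|G(\theta)-G(\theta')\|\le M\big(|\theta-\theta'|^{2s}+2|\theta-\theta'|^s\big),$$
and (4.1) follows.

Assume $M>0$, and let $K=\{p\le1\}$. By subadditivity and Carathéodory's theorem, $p\le n+1$ on the closed convex hull of $K$. Choose a unit vector $\eta$ with $\|G(\eta)\|=M$, and $t>0$ with $t^s\sqrt M=2n$. Then $t\eta$ is not in this convex hull, which is symmetric. So there is $\xi$ with $|\xi\cdot\theta|\le1$ on $K$ and $\xi\cdot t\eta\ge1$. By homogeneity,
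$$|\xi\cdot\theta|^{2s}\le\|G(\theta)\|\quad\text{for all }\theta,\qquad|\xi|^{2s}\ge\frac M{4n^2}.$$
Now (1.3) gives $\int\|G\|\,d\mu\ge\lambda M/(4n^2)$. Setting $\delta=\lambda/(8n^2\Lambda)$, we deduce that
$$E=\{\theta\in S^{n-1}:\|G(\theta)\|\ge\delta M\}\quad\text{satisfies}\quad\mu(E)\ge\frac\lambda{8n^2}.$$

Split the sphere into $J$ Borel sets of diameter at most $(\delta/4)^{1/s_0}$, with $J$ depending only on $n$, $s_0$ and $\delta$. One of them meets $E$ in a set $E'$ with $\mu(E')\ge\lambda/(8n^2J)$. For $\theta,\theta'\in E'$, (4.1) gives
$$2\langle G(\theta),G(\theta')\rangle=\|G(\theta)\|^2+\|G(\theta')\|^2-\|G(\theta)-G(\theta')\|^2\ge\delta^2M^2.$$
For all other pairs the product is nonnegative, by hypothesis. Therefore
$$\Big\|\int G\,d\mu\Big\|^2\ge\tfrac12\delta^2M^2\mu(E')^2.\qquad\square$$

We can now give the

*Proof of Theorem 1.1.* *Step 1: smooth domains.* Assume that $\Omega$ is $C^\infty$. With the norm $\|L_0u\|_{L^2(\Omega)}$, the space $X(\Omega)$ is isometric to $L^2(\Omega)$. By Grubb's theorem [Gr], if $u\in X(\Omega)$ and $L_0u\in C^\infty(\overline\Omega)$, then $u\in\mathcal E$. Hence $\mathcal E\cap X(\Omega)$ is dense in $X(\Omega)$.

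For $u\in\mathcal E$, Proposition 3.2 and Lemma 2.4 allow us to apply Lemma 4.1 to $G(\theta)=D_\theta u$. This gives
$$\sup_{|\theta|=1}\|D_\theta u\|_{L^2(\Omega)}\le C\|Lu\|_{L^2(\Omega)} \tag{4.2}$$
for every $L$ satisfying (1.3). Taking $L=L_0$, we see that each $D_\theta$ is bounded from $X(\Omega)$ to $L^2(\Omega)$, uniformly for $|\theta|=1$. By density, (1.4), (2.2), (4.1) and (4.2) hold for all $u\in X(\Omega)$.

The operators $(1-t)L_0+tL$, $t\in[0,1]$, satisfy (1.3) uniformly in $t$. By (4.2) and the method of continuity, $L$ maps $X(\Omega)$ onto $L^2(\Omega)$. By uniqueness, the weak solution of $Lu=f$ belongs to $X(\Omega)$ and satisfies (4.2).

*Step 2: general domains.* Take smooth convex domains $\Omega_j\uparrow\Omega$, and let $u_j\in X(\Omega_j)$ solve $Lu_j=f$ in $\Omega_j$. Then $u_j$ is the orthogonal projection of $u$ on $H^s_{\Omega_j}$ for the energy of $L$.

The union of these spaces is dense in $H^s_\Omega$, as one sees by dilating functions towards an interior point. Hence $u_j\to u$ in $H^s(\mathbb R^n)$, and $D_\theta u_j\to D_\theta u$ as distributions. The constants in Step 1 do not depend on the domain. By lower semicontinuity,
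$$\|D_\theta u\|_{L^2(\Omega)}\le C\|f\|_{L^2(\Omega)},\qquad\|D_\theta u-D_{\theta'}u\|_{L^2(\Omega)}\le C|\theta-\theta'|^s\|f\|_{L^2(\Omega)} \tag{4.3}$$
for all unit vectors $\theta,\theta'$.

It follows that $L'u\in L^2(\Omega)$ for every operator $L'$ of the form (1.2). Thus all operators satisfying (1.3) have the same space of solutions, namely $X(\Omega)$. $\square$

*Proof of Theorem 1.2.* We first prove (2.2) for $u\in X(\Omega)$. Its right hand side need not pass to the limit under approximation of the domain, so we choose the approximating equation according to $\Pi$.

Fix $\varepsilon>0$. Let $L=T_0^\Pi+\varepsilon L_0$ and $f=Lu$, and let $u_j$ be as in Step 2 above. By (1.4) in $\Omega_j$, we have $\int_{\Omega_j}T_0u_j\,L_0u_j\ge0$. Hence, by (2.2) in $\Omega_j$,
$$\sum_{k\ne0}\frac1{w_k}\|T_ku_j\|^2_{L^2(\Omega_j)}\le\|T_0u_j\|^2_{L^2(\Omega_j)}\le\|Lu_j\|^2_{L^2(\Omega_j)}\le\|T_0u+\varepsilon L_0u\|^2_{L^2(\Omega)}.$$
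We let $j\to\infty$, using lower semicontinuity, and then $\varepsilon\downarrow0$. This proves (2.2). Now (1.4) follows from (4.3) and Lemma 2.4.

Let us prove (1.5). Norms are in $L^2(\Omega)$. Since $w_k\le s/(1+s)$, Parseval's identity and (2.2) give
$$\frac1\pi\int_0^\pi\|D_{e_\varphi}u\|^2d\varphi\le\frac{1+2s}{1+s}\,\|T_0^\Pi u\|^2. \tag{4.4}$$
We average over all planes $\Pi$. Let $V$ be the left hand side of (1.5), and let $A=\|L_0u\|^2$. The average of the left hand side of (4.4) is $A+V$. We claim that the average of $\|T_0^\Pi u\|^2$ is at most $A+\frac{n-2}{2(n-1)}V$.

This is clear for $n=2$. For $n\ge3$, expand $\theta\mapsto D_\theta u$ in even spherical harmonics, and let $\alpha=(n-2)/2$. By the Funk–Hecke formula, the squared norm of the component of degree $2k$ enters the average with the factor
$$\frac1\pi\int_0^\pi\frac{C_{2k}^\alpha(\cos\varphi)}{C_{2k}^\alpha(1)}\,d\varphi=\frac{(\alpha)_k\,(1/2)_k}{(\alpha+1/2)_k\,k!}.$$
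Here $C^\alpha_{2k}$ is the Gegenbauer polynomial. Its mean in $\varphi$ is $((\alpha)_k/k!)^2$, and its value at $1$ is $(2\alpha)_{2k}/(2k)!$. The factor decreases in $k$ and equals $\frac{n-2}{2(n-1)}$ for $k=1$. This proves the claim.

Therefore
$$(1+s)(A+V)\le(1+2s)\Big(A+\frac{n-2}{2(n-1)}V\Big),$$
which is (1.5). $\square$

## 5. Equations with measurable kernels

Let $u\in X(\Omega)$. When $n=2$, (2.2) shows that $\theta\mapsto D_\theta u(x)$ has a representative $g_x\in\mathcal H$, hence a continuous one, for a.e. $x$. In any dimension, $D_\theta u(x)$ belongs to $L^2(\Omega\times S^{n-1})$. Thus $L_{ab}u(x)$ is well defined in each of the cases (i)–(iii).

*Proof of Theorem 1.3.* *Step 1.* We claim that $L_{ab}=\kappa_{ab}(x)\tilde L_{ab}$, with $\lambda\le\kappa_{ab}\le\Lambda$, in such a way that
$$\Big\|\sup_{a,b}|\tilde L_{ab}u-\bar Lu|\Big\|_{L^2(\Omega)}\le k\,\|\bar Lu\|_{L^2(\Omega)}\qquad\text{for all }u\in X(\Omega). \tag{5.1}$$
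Here $\bar L$ is a fixed nondegenerate operator of the form (1.2), and $k<1$ depends only on $n,\lambda,\Lambda$.

In case (i), take $\bar L=L_0=T_0$, and let $\kappa_{ab}$ be the mass of $\mu_{ab}$. Let $\mu=\mu_{ab}/\kappa_{ab}$ and $\hat\mu_j=\int e^{2ij\varphi}d\mu$. By Cauchy–Schwarz,
$$|\tilde L_{ab}u-L_0u|^2\le N(g_x)^2\sum_{j\ne0}w_j|\hat\mu_j|^2.$$
By Lemma 2.1 and (1.3),
$$\sum_{j\ne0}w_j|\hat\mu_j|^2=1-\frac1{c_0}\iint|\sin(\varphi-\varphi')|^{2s}d\mu\,d\mu\le1-\frac\lambda\Lambda.$$
Thus (2.2) gives (5.1) with $k^2=1-\lambda/\Lambda$.

In case (ii), take $\bar L=L_0$ and $\kappa_{ab}=\int m_{ab}\,d\theta$. Dropping the indices, we have
$$\int\Big(\frac m\kappa-1\Big)^2d\theta\le\frac{(\Lambda-\kappa)(\kappa-\lambda)}{\kappa^2}\le\frac{(\Lambda-\lambda)^2}{4\lambda\Lambda}\le\frac1{2s}.$$
Moreover,
$$\tilde Lu-L_0u=\int\Big(\frac m\kappa-1\Big)(D_\theta u-L_0u)\,d\theta.$$
By Cauchy–Schwarz and (1.5), we obtain (5.1) with $k^2=(n-1)/n$.

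In case (iii), take $\bar L=L_1+L_2$ and $\kappa_{ab}=(\sigma_{ab}+\tau_{ab})/2$. Then
$$\tilde L_{ab}-\bar L=\frac{\sigma_{ab}-\tau_{ab}}{\sigma_{ab}+\tau_{ab}}\,(L_1-L_2).$$
By (1.4), $\|L_1u-L_2u\|\le\|L_1u+L_2u\|$ in $L^2(\Omega)$. This gives (5.1) with $k=(\Lambda-\lambda)/(\Lambda+\lambda)$.

*Step 2.* Define
$$\tilde{\mathrm I}u=\inf_b\sup_a\big(\tilde L_{ab}u+c_{ab}/\kappa_{ab}\big).$$
Since $\kappa_{ab}$ lies between two positive constants, $\tilde{\mathrm I}u$ and $\mathrm I(u,\cdot)$ vanish at the same points.

By Theorem 1.1, $\bar L:X(\Omega)\to L^2(\Omega)$ is invertible. Consider the map
$$\Phi(f)=f-\tilde{\mathrm I}(\bar L^{-1}f).$$
By (5.1), $\Phi$ is a contraction of $L^2(\Omega)$ with constant $k$. Also $|\Phi(0)|\le F/\lambda$. Its unique fixed point $f$ gives the unique solution $u=\bar L^{-1}f$, and $\|f\|\le\|F\|/(\lambda(1-k))$. The estimate now follows from Theorem 1.1. $\square$

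## 6. Concave equations

Let $M^\pm$ be the extremal operators of the class $\mathcal L_*$. Inequalities are understood in the viscosity sense of [CS1], and $B_R^+=B_R\cap\{x_n>0\}$. We use two results of [RS].

**(A)** [RS, Proposition 1.1], after truncation and scaling. There is $\bar\alpha>0$ with the following property. Let $w$ be continuous, with $M^-w\le0\le M^+w$ in $\{x_n>0\}$ and $w=0$ in $\{x_n\le0\}$. Assume that $\|w\|_{L^\infty(B_\rho)}\le A\rho^b$ for all $\rho\ge R$, where $b<2s$. Then, for $0<\alpha\le\bar\alpha$,
$$\|w/x_n^s\|_{L^\infty(B_R^+)}+R^\alpha[w/x_n^s]_{C^\alpha(B_R^+)}\le CAR^{b-s}.$$

**(B)** [RS, Lemma 5.2]. A continuous function on $\mathbb R$ that vanishes in $\mathbb R_-$, is $s$-harmonic in $\mathbb R_+$, and grows like a power less than $2s$, is a multiple of $x_+^s$.

Fix $\kappa\in(0,s)$. The next lemma is a variant of the Liouville theorem in [RS].

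**Lemma 6.1.** *Let $v\in C(\mathbb R^n)$ vanish in $\{x_n\le0\}$, with $\|v\|_{L^\infty(B_R)}\le CR^{s+\kappa}$ for $R\ge1$. Assume that $M^-w\le0\le M^+w$ in $\{x_n>0\}$, both for $w=v$ and for $w=v(\cdot+y)-v$ whenever $y_n=0$. Then $v$ is a multiple of $(x_n)_+^s$.*

*Proof.* Fix a unit vector $e$ with $e_n=0$. Let $v_t=v(\cdot+te)-v$ and $\alpha=\frac12\min\{\bar\alpha,1-\kappa\}$. Consider the statement
$$\|v_t\|_{L^\infty(B_R)}\le Ct^\sigma R^{s+\kappa-\sigma}\qquad\text{for }R\ge1,\ 0<t\le R. \tag{6.1}$$
It holds for $\sigma=0$. Assume that it holds for some $\sigma\in[0,\kappa]$. Since $v_{2t}-2v_t=v_t(\cdot+te)-v_t$, (A) gives
$$\|v_{2t}-2v_t\|_{L^\infty(B_R)}\le Ct^{\sigma+\alpha}R^{s+\kappa-\sigma-\alpha}.$$
Choose $j\ge0$ with $R/2<2^jt\le R$, and write
$$v_t=2^{-j}v_{2^jt}-\sum_{i=0}^{j-1}2^{-i-1}\big(v_{2^{i+1}t}-2v_{2^it}\big).$$
As $\sigma+\alpha<1$, we obtain (6.1) with $\sigma+\alpha$ in place of $\sigma$.

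After finitely many steps, (6.1) holds with some $\sigma>\kappa$. Letting $R\to\infty$ in (A), we find $v_t=0$. Hence $v$ depends only on $x_n$. On such functions, every operator in $\mathcal L_*$ is a positive multiple of $D_{e_n}$. The lemma follows from (B). $\square$

Let now $u$ be as in Theorem 1.4, normalized so that $\|f\|_{C^\gamma(\overline\Omega)}\le1$. Let $\delta$ be the signed distance to $\partial\Omega$, positive inside. It is the infimum of the affine functions $\ell$ with $|\nabla\ell|=1$ for which $\{\ell>0\}$ is a supporting half-space of $\Omega$. In particular $\delta$ is concave.

Fix such an $\ell$, and let $\Gamma_0=2\operatorname{diam}\Omega$. The function $\phi=(\ell(\Gamma_0-\ell))_+^s$ satisfies $D_\theta\phi=-c|\theta\cdot\nabla\ell|^{2s}$ in $\Omega$, with $c>0$. By comparison,
$$|u|\le C_1\ell_+^s\qquad\text{in }\mathbb R^n. \tag{6.2}$$

Given $x\in\Omega$, let $z$ be a nearest boundary point, and let $\ell(y)=(y-z)\cdot\frac{x-z}{|x-z|}$. This is one of the supporting functions above. We define
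$$h_x(\rho)=\sup_{B_\rho(z)}(\ell-\delta),\qquad\psi_x(r)=r^{s+\kappa}\Big(1+\sup_{\rho\ge r}\frac{h_x(\rho)^s}{\rho^{s+\kappa}}\Big).$$
Note that $0\le h_x(\rho)\le2\rho$, and that $B_\rho(z)\cap\{\ell>h_x(\rho)\}\subset\Omega$. Moreover, for $R\ge1$,
$$\psi_x(Rr)\le R^{s+\kappa}\psi_x(r),\qquad h_x(r)^s+r^{s+\kappa}\le\psi_x(r). \tag{6.3}$$

**Lemma 6.2.** *For every $x\in\Omega$ and $r>0$ there is $a\in\mathbb R$ such that*
$$\|u-a\ell_+^s\|_{L^\infty(B_{Rr}(z))}\le CR^{s+\kappa}\psi_x(r)\qquad\text{for all }R\ge1.$$
*The constant $C$ does not depend on $x$, $r$, $u$ or $\mathrm I$.*

*Proof.* Let $\omega(r)=\min_a\|u-a\ell_+^s\|_{L^\infty(B_r(z))}$, attained at $a(r)$. By (6.2), $\omega(r)\le C_1r^s$ and $|a(r)|\le2C_1$. We also have
$$|a(2r)-a(r)|\,r^s\le\omega(r)+\omega(2r).$$
Summing over dyadic scales, we find that
$$\omega(Rr)\le AR^{s+\kappa}\ \ \forall R\ge1\quad\Longrightarrow\quad\|u-a(r)\ell_+^s\|_{L^\infty(B_{Rr}(z))}\le CAR^{s+\kappa}\ \ \forall R\ge1. \tag{6.4}$$
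In view of (6.3), it is enough to show that $\omega\le C\psi_x$.

Assume that this is false. Then there are solutions $u_j$, operators $\mathrm I_j$, points $x_j$ and radii $r_j'>0$ such that
$$\Theta_j=\sup_{r\ge r_j'}\frac{\omega(r)}{\psi(r)}\to\infty.$$
Here $\omega$, $\psi$, $h$ and $a$ refer to $u_j$ and $x_j$. Each $\Theta_j$ is finite, since $\omega/\psi\le C_1r^{-\kappa}$. Choose $r_j\ge r_j'$ with $\omega(r_j)\ge\frac12\Theta_j\psi(r_j)$. Then $r_j\to0$, and $\omega(Rr_j)\le2R^{s+\kappa}\omega(r_j)$ for $R\ge1$.

After a rigid motion we have $z=0$ and $\ell(y)=y_n$. Set
$$v_j(y)=\frac{u_j(r_jy)-a(r_j)(r_jy_n)_+^s}{\omega(r_j)}.$$
By (6.4) and the definition of $\omega$,
$$\|v_j\|_{L^\infty(B_R)}\le CR^{s+\kappa}\quad\text{for }R\ge1,\qquad\min_a\|v_j-a(y_n)_+^s\|_{L^\infty(B_1)}=1. \tag{6.5}$$

Fix $R\ge1$ and let $\varepsilon_j=h(Rr_j)/r_j$. By (6.3),
$$h(Rr_j)^s\le2R^{s+\kappa}\,\omega(r_j)/\Theta_j.$$
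Since $\omega(r_j)\le C_1r_j^s$, this gives $\varepsilon_j\to0$. Together with (6.2), it also gives
$$|v_j|\le CR^{s+\kappa}/\Theta_j\to0\qquad\text{in }B_R\cap\{y_n\le\varepsilon_j\}.$$
In $B_R\cap\{y_n>\varepsilon_j\}$, (3.1) shows that $v_j$ solves a translation invariant equation, elliptic with respect to $\mathcal L_*$. Its right hand side is bounded by
$$r_j^{2s}/\omega(r_j)\le2r_j^{s-\kappa}/\Theta_j\to0.$$

The exterior ball barrier [RS, Lemma 3.3] now yields $|v_j|\le o(1)+C_R(y_n)_+^s$ in $B_{R/2}$. By the interior Hölder estimate of [CS1], a subsequence of $v_j$ converges locally uniformly in $\mathbb R^n$. The limit $v$ is continuous and vanishes in $\{y_n\le0\}$.

By [CS1, Lemma 5.8], the tangential increments of $v_j$ satisfy the extremal inequalities, with right hand sides tending to zero. The growth in (6.5) is less than $2s$, so these inequalities and those for $v_j$ pass to the limit [CS2]. By Lemma 6.1, $v$ is a multiple of $(y_n)_+^s$. This contradicts (6.5). $\square$

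The next lemma says that a convex surface is flat on average. Let $A_r=\{r<\delta\le2r\}$.

**Lemma 6.3.** *There are $\rho_0,C>0$, depending only on $\Omega$, such that*
$$\int_{A_r}h_x(\rho)\,dx\le Cr\rho^2\qquad\text{for }0<r\le\rho\le\rho_0.$$

*Proof.* Let $\mathfrak m=-\Delta\delta$, which is a nonnegative measure. The function $w=\ell-\delta$ is convex, nonnegative, and vanishes at $z$. So its supremum in $B_\rho(z)$ is controlled by its mean over $\partial B_t(z)$, for any $t\in(2\rho,3\rho)$. By convexity along rays, $w\le t\,\partial_rw$ on this sphere. The divergence theorem gives, for $x\in A_r$,
$$h_x(\rho)\le C\rho^{2-n}\mathfrak m(B_{3\rho}(z))\le C\rho^{2-n}\mathfrak m(B_{5\rho}(x)).$$
The level sets of $\delta$ are boundaries of convex sets. By the coarea formula, $|A_r\cap B_{5\rho}(y)|\le Cr\rho^{n-1}$ for every $y$. Hence, by Fubini's theorem,
$$\int_{A_r}h_x(\rho)\,dx\le Cr\rho\;\mathfrak m(\{|\delta|\le7\rho\}).$$

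It remains to show that the last measure is at most $C\rho$. Let $P(t)$ be the perimeter of $\{\delta>t\}$, and assume that $B_{r_0}\subset\Omega$. For $|t|<r_0$,
$$(1-|t|/r_0)\,\Omega\subset\{\delta>t\}\subset(1+|t|/r_0)\,\Omega.$$
Perimeter is monotone on convex sets, so $|P(t)-P(0)|\le C|t|$ for small $t$. Take a cutoff $\chi\ge0$ with $\chi=1$ on $[-7\rho,7\rho]$, supported in $[-8\rho,8\rho]$, and with $|\chi'|\le C/\rho$. Since $|\nabla\delta|=1$ a.e.,
$$\int\chi(\delta)\,d\mathfrak m=\int\chi'(\delta)\,dx=\int\chi'(t)\big(P(t)-P(0)\big)dt\le C\rho.\qquad\square$$

Finally, we give the

*Proof of Theorem 1.4.* We may assume that $1/s<p<2/s$. Choose $\kappa\in(1/p,s)$.

Let $x\in\Omega$ and $r=d(x)$, and let $a$ be given by Lemma 6.2. The function
$$W(y)=\frac{(u-a\ell_+^s)(x+ry)}{\psi_x(r)}$$
satisfies $|W(y)|\le C(1+|y|)^{s+\kappa}$. By (3.1) and (6.3), it solves $\mathrm IW=\tilde f$ in $B_1$, with $\|\tilde f\|_{C^\gamma(B_1)}\le C$.

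Let $\chi\in C_c^\infty(B_3)$ be equal to $1$ in $B_2$. Then
$$\inf_{a'}\big(L_{a'}(\chi W)+c_{a'}\big)=0\quad\text{in }B_1,\qquad c_{a'}=L_{a'}((1-\chi)W)-\tilde f.$$
The functions $c_{a'}$ are bounded in $C^\gamma(B_1)$, because the kernels are $C^\gamma$ away from the origin.

For concave equations with Hölder kernels and Hölder $c_{a'}$, Serra [Se, Theorem 1.3] proved that bounded viscosity solutions satisfy an interior $C^{2s+\alpha}$ estimate, for some $\alpha>0$. Thus $\|W\|_{C^{2s+\alpha}(B_{1/2})}\le C$. With the growth bound on $W$, this gives $|D_\theta W(0)|\le C$ for $|\theta|=1$. Using (3.1) again,
$$U(x):=\sup_{|\theta|=1}|D_\theta u(x)|\le C\,d(x)^{-2s}\psi_x(d(x)).$$

In particular, $U$ is bounded away from $\partial\Omega$. For $x\in A_r$ with $r$ small, and summing over $\rho=2^ir\le\rho_0$ with $i\ge0$, we have
$$U(x)\le Cr^{\kappa-s}\Big(1+\sum_\rho\rho^{-s-\kappa}h_x(\rho)^s\Big).$$
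Since $sp>1$ and $h_x(\rho)\le2\rho$, Lemma 6.3 gives
$$\|h_x(\rho)^s\|_{L^p(A_r)}\le Cr^{1/p}\rho^{s+1/p}.$$
Also $|A_r|\le Cr$. As $\kappa>1/p$, we obtain
$$\|U\|_{L^p(A_r)}\le Cr^{\kappa-s+1/p}\Big(1+\sum_\rho\rho^{1/p-\kappa}\Big)\le Cr^{2/p-s}.$$
The exponent is positive, so we can sum over dyadic values of $r$. $\square$

**Remark 6.4.** The threshold $2/s$ cannot be improved. Let $n=2$ and $p>2/s$, and take $\varepsilon\in(0,s)$ with $p(s-\varepsilon)\ge2$.

By [CRS, Lemma 4.1], there are a sector $\Gamma=\{x_2>b|x_1|\}$, with $b>0$, and a function $\Phi$ with the following properties. It is homogeneous of degree $s+\varepsilon$, comparable to $\operatorname{dist}(x,\Gamma^c)^{s+\varepsilon}$, and satisfies $(-\Delta)^s\Phi\le0$ in $\Gamma$.

Let $\Omega=\Gamma\cap B_3$, and let $u\in H^s_\Omega$ solve $(-\Delta)^su=1$ in $\Omega$. Hopf's lemma gives $u\ge c\Phi$ in $B_2\setminus B_1$. Comparison with $c\Phi\chi_{B_2}$, for $c$ small, then gives $u\ge c\Phi$ in $B_1$.

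For small $t>0$, the chord $I_t=\Omega\cap\{x_2=t\}$ has length $2t/b$. The Green representation for the one-dimensional fractional Laplacian on $I_t$ gives
$$ct^{1+s+\varepsilon}\le\int_{I_t}u\le Ct^{2s}\int_{I_t}|D_{e_1}u|.$$
By Hölder's inequality, $\int_{I_t}|D_{e_1}u|^p\ge ct^{1-p(s-\varepsilon)}$, which is not integrable at $t=0$. Hence $D_{e_1}u\notin L^p(\Omega)$.
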